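\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Hs}{\mathsf H}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\VV}{\mathcal V}
\newcommand{\KK}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathbf D}
\newcommand{\dd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator*{\slim}{s-lim}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}

\title{Dollard dynamics with bound states. The critical decay\\
for the completeness of asymptotic fields}
\author{Claude}
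\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how slowly a pair interaction may decay if Dollard's method is to
give a complete set of free asymptotic fields. For a Bose or Fermi field with a
pair potential of any sign, decaying like $|x|^{-\mu}$, the critical exponent is
$\mu_2=(\sqrt{17}-3)/2=0.56\ldots$ For $\mu>\mu_2$ a single modified LSZ
formula gives asymptotic fields for the particles and for all their bound
states. These fields are canonical, free and complete. Completeness for general
potentials was previously known for $\mu>\sqrt3-1=0.73\ldots$ For $\mu<\mu_2$
completeness can fail: we construct a three-body channel in which a pair
dissociates at a sublinear rate. For distinguishable particles the same
construction works for all $\mu<\sqrt3-1$, so that the exponent of Enss and
Derezi\'nski cannot be lowered.
\end{abstract}

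\section{Introduction}

For slowly decaying interactions the free evolution must be replaced, at large
times, by a modified reference dynamics \cite{Do}. Morchio and Strocchi
\cite{MS} have examined the consequences for the Lehmann--Symanzik--Zimmermann
(LSZ) construction. Their general result (\cite{MS}, Proposition 2.2) is
conditional. If the M{\o}ller operators exist and have invariant ranges, they
intertwine the time evolution with a unique unitary group, the
\emph{asymptotic dynamics}. For one field with \emph{repulsive Coulomb}
interaction they carry the construction through (\cite{MS}, Propositions 5.1,
5.2): a modified LSZ limit gives free canonical fields, and
$H=H_0(\psi_{out/in})$. Their proof uses the absence of bound states and takes
asymptotic completeness from $N$-body theory. A related LSZ formalism for one
particle in a repulsive Coulomb field is developed in \cite{PU}.

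For pair potentials decaying like $|x|^{-\mu}$, completeness is known if
$\mu>\sqrt3-1$. This is due to Enss \cite{En} for three particles and to
Derezi\'nski \cite{De} in general; see also \cite{DG,HS}. Yafaev \cite{Ya2}
showed that it can fail for $\mu<1/2$. The results in the intermediate range
require sign or virial conditions on the potentials \cite{Wa,Ge,Sk1,Ki}, and
the general question is listed as open in \cite{So}.

Our purpose is to find \emph{the range of decay rates in which the conclusions
of \cite{MS} hold, with no assumption on the sign of the potential or on the
bound states}. The answer involves the positive roots $\mu_m$ of
$\mu^2+(m+1)\mu=2$, $m=1,2$:
\begin{equation}
\mu_1=\sqrt3-1,\qquad \mu_2=\tfrac12(\sqrt{17}-3).
\end{equation}

In Section 2 we prove existence and completeness of the M{\o}ller operators for
any number of identical particles and all $\mu>\mu_2$, and we identify the
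asymptotic dynamics of every channel. The gain over $\mu_1$ arises because a
cluster of identical particles has no dipole moment about its centre of mass.

In Section 3 we obtain the asymptotic fields of the particles and of their
bound states as strong LSZ limits, with one Dollard correction for all
channels. They generate the whole Hilbert space, and $H$ is their free
Hamiltonian. Attractive Coulomb potentials and bound states at thresholds are
included.

In Section 4 we show that the range is optimal. There is one pair potential,
with every decay exponent $\mu<\mu_2$, for which three identical bosons or
fermions have an additional channel. For three distinguishable particles there
are radial potentials with the same property and with every exponent
$\mu<\mu_1$.

Both results are proved at the critical exponent itself, with logarithmic
corrections. For identical particles, the decay
$|x|^{-\mu_2}\ln^\kappa|x|$ gives completeness if $\kappa<-1$ and admits a
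counterexample if $\kappa$ is large. We do not decide the remaining values of
$\kappa$, which include $\kappa=0$, nor the corresponding endpoint for $\mu_1$.

\section{M{\o}ller operators and asymptotic dynamics}

\subsection{The model and the reference dynamics}

\begin{Definition}
$\VV(\mu,\kappa)$ is the class of potentials $v=v_c+v_l$ on $\R^3$, with
$v_c,v_l$ real and even, $v_c\in L^2$ of compact support, and
$$|\partial^\alpha v_l(x)|\le C_\alpha\langle x\rangle^{-\mu-|\alpha|}
\ln^\kappa(2+|x|)\qquad\text{for all }\alpha .$$
\end{Definition}

If $\mu>\mu'$, then $\VV(\mu,\kappa)\subset\VV(\mu',\kappa')$ for all
$\kappa,\kappa'$. Coulomb potentials of either sign belong to $\VV(1,0)$.

Statistics will be imposed in Section 3. Here we consider, on $L^2(X)$ with
$X=\R^{3N}$,
$$H=\tfrac12p^2+\sum_{i<k}v(x_i-x_k),\qquad U(t)=e^{-itH}.$$
For a partition $a$ of $\{1,\dots,N\}$ into clusters, $X_a$ is the subspace on
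which the particles of each cluster coincide. We write $x=x_a+x^a$, with
$x^a\in X^a=X_a^\perp$. The set $Z_a\subset X_a$ consists of the points at
which different clusters have different positions, so that $X$ is the disjoint
union of the $Z_a$. Omitting the intercluster potentials gives
$H_a=\frac12p_a^2+H^a$. The scattering space of $a$ is
$\HH_a=L^2(X_a)\otimes\HH_{pp}(H^a)$.

We write the Dollard correction in position space, as in \cite{DG2}, and cut it
off so that it does not act inside bound clusters:
\begin{equation}\label{Lambda}
\Lambda_t=\exp\Big(-i\sum_{i<k}\vartheta_t(x_i-x_k)\Big),\qquad
\vartheta_t(x)=\one_{\{|x|^2\ge|t|\}}\int_0^t v_l(sx/t)\,ds .
\end{equation}

\begin{Theorem}\label{moller}
Let $v\in\VV(\mu_2,\kappa)$ with $\kappa<-1$; in particular, $v$ may be any
element of $\VV(\mu,0)$ with $\mu>\mu_2$. Then, for every $N$,

\noindent 1) the limits
$\Omega^a_\pm=\slim_{t\to\pm\infty}U(t)^*\Lambda_t\,e^{-itH_a}$ exist on
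$\HH_a$;

\noindent 2) $\bigoplus_a\Ran\Omega_\pm^a=L^2(X)$;

\noindent 3) $U(s)\,\Omega^a_\pm=\Omega^a_\pm\,e^{-isH_a}$, i.e., the ranges
are invariant and the asymptotic dynamics is the free motion of the bound
clusters.
\end{Theorem}

By time reversal it is enough to treat $t\to+\infty$. We use two known results.

\medskip\noindent
{\bf (V)} \emph{Asymptotic velocity} (\cite{De}; \cite{DG}, Section 6.6). For
$v\in\VV(\mu,0)$, $\mu>0$, there is a vector $P^+$ of commuting self-adjoint
operators such that $j(P^+)=\slim U(t)^*j(x/t)U(t)$ for all continuous $j$
vanishing at infinity. The same holds for $H^a$ on $L^2(X^a)$, and there the
states of zero asymptotic velocity are exactly those of $\HH_{pp}(H^a)$.

\medskip\noindent
{\bf (Y)} \emph{Yafaev's function} (\cite{Ya1}; \cite{Sk2}, Section 3.1). Let
$\{Y_b\}$ be a finite family of subspaces of a Euclidean space $Y$, closed
under intersection and containing $Y$ and $\{0\}$. There is a convex function
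$M$, homogeneous of degree one, smooth and positive on $Y\setminus\{0\}$, which
near each nonzero point of each $Y_b$ depends only on the projection $y_b$.
Given $u\ne0$, one can arrange that $M(y)=\mathrm{const}\,|y_b|$ near $u$,
where $Y_b$ is the smallest subspace of the family containing $u$.

\medskip
In this section $\mu=\mu_2$ and
\begin{equation}\label{delta}
\delta=\frac2{2+\mu}=\frac{1+\mu}2=0.78\ldots
\end{equation}
The symbol $\sim$ means that the difference tends to zero in norm as
$t\to\infty$, and $\Hs^s$ is the Sobolev space, with norm $\|\cdot\|_s$.
Heisenberg derivatives $\DD=\partial_t+i[H(t),\,\cdot\,]$ are understood as
quadratic forms, and $t\ge t_0$ with $t_0$ large.

\subsection{Separation of the clusters}

Call a smooth function $G$ \emph{adapted} if, for each pair $i,k$, one has
$\nabla_iG=\nabla_kG$ near $\{x_i=x_k\}$. Apply (Y) to the subspaces $X_b$ and
$\{0\}$, and put
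\begin{equation}\label{G}
G=\Phi\circ M,
\end{equation}
with $\Phi$ smooth, convex, constant near $0$ and equal to the identity for
large argument. Then $G$ is convex and adapted, and in fact
$\nabla_iG=\nabla_kG$ for $|x_i-x_k|\le c\langle x\rangle$. Its derivatives are
bounded, and $G-x\cdot\nabla G$ has compact support. The same construction
applies on $X^a$, for the pairs inside the clusters. Because of adaptedness,
$v_c$ commutes with all the observables used below.

Fix $a$ and a compact set $\KK\subset Z_a$. Choose $\epsilon>0$ and an adapted
$j\in C_0^\infty(X)$, equal to $1$ near $\KK$ and supported where all
intercluster distances exceed $2\epsilon$. One may take
$j=j_1(x_a)j_2(M(x^a))$, with $j_2$ supported near $0$. Let $\chi$ be smooth,
with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Put
$v_t(x)=\chi(|x|/\epsilon t)\,v_l(x)$ and, summing over the intercluster pairs,
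$$W_1(t,x)={\sum}'v_t(x_i-x_k),\qquad W_0(t,x)=W_1(t,x_a).$$
Then $|\partial_x^\alpha W_i|\le C_\alpha t^{-\mu-|\alpha|}\ln^\kappa t$ and
$|\partial_tW_i|\le Ct^{-1-\mu}$. Let $U_i(t)$ be the evolution generated by
$H_a+W_i(t)$, with $U_i(t_0)=1$. Since $\partial_tW_i$ is integrable, $U_i(t)$
and its inverse are uniformly bounded on $\Hs^{1}$, hence on $\Hs^{-1}$.

The first step is standard \cite{Ya1,De}; we include the proof for this choice
of cutoffs.

\begin{Lemma}\label{sep}
If $a$ has at least two clusters, $U_1(t)^*j(x/t)U(t)$ and its adjoint converge
strongly.
\end{Lemma}

\begin{proof}
For $G$ as in \eqref{G}, or for $G=j$, the operator
$\Gamma^G_t=\DD\big(tG(x/t)\big)$ is uniformly bounded from $\Hs^1$ to $L^2$.
For both evolutions,
$$\DD\Gamma^G_t=Q_t^G+O(t^{-1-\mu}),\qquad
Q^G_t=t^{-1}(p-x/t)\cdot G''(x/t)(p-x/t).$$
If $G$ is convex, the integral of the expectation of $Q_t^G\ge0$ along the
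orbit of $\phi$ is therefore at most $C\|\phi\|_1^2$.

Let $u\in\supp j\cap Z_b$; then $u\neq0$. Near $u$, $j$ depends only on $x_b$.
By (Y), and taking $\Phi',\Phi''>0$ at $M(u)$, there is a $G$ whose Hessian is
positive definite on $X_b$ near $u$. By compactness, $\pm j''\le G''$
everywhere for a finite positive combination $G$ of such functions.

The two Hamiltonians agree on the support of $j(x/t)$. By the Schwarz
inequality, $U_1^*\Gamma^j_tU\phi$ thus converges in $\Hs^{-1}$ for
$\phi\in\Hs^1$. It is the derivative of $t\,U_1^*j(x/t)U\phi$, so that
$U_1^*j(x/t)U\phi$ converges in $\Hs^{-1}$. Being bounded in $\Hs^1$, it
converges in $L^2$. The adjoint is treated in the same way.
\end{proof}

\subsection{Removal of the tidal forces}

Write $z=x^a$. The $z_i$ sum to zero in each cluster, and all pairs interact
through the same even potential. Hence $W_1$ has no term linear in $z$, and
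\begin{equation}\label{tidal}
\begin{split}
|W_1-W_0|&\le Ct^{-2-\mu}\ln^\kappa t\ \min(|z|,t)^2,\\
|\nabla_z(W_1-W_0)|&\le Ct^{-2-\mu}\min(|z|,t).
\end{split}
\end{equation}

\begin{Proposition}\label{key}
Let $\{i,i'\}=\{0,1\}$. If $\one_{\{|z|\ge\eta t\}}U_i(t)\phi\to0$ for every
$\eta>0$, then $U_{i'}(t)^*U_i(t)\phi$ converges.
\end{Proposition}

The scale $t^\delta$, the observables $g_t,\gamma_t$ below and the use of
double commutators are due to Derezi\'nski \cite{De}; see also \cite{HS}. To
exploit \eqref{tidal} we need to control the square of the cluster size. This
is done in Steps 1 and 2, by estimating the incoming part of the state at every
scale.

\begin{proof}
We may assume $X^a\neq\{0\}$. Let $g$ be the function \eqref{G} for $X^a$, and
put
$$g_t=t^\delta\big(g(z/t^\delta)-C_0\big),\qquad \gamma_t=\DD g_t,\qquad
\beta_t=g_t-t\gamma_t .$$
The first order operators $\gamma_t,\beta_t$ are self-adjoint and do not depend
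on $i$. If $V^a$ denotes the potential in $H^a$, then $c_t=\DD\gamma_t$ is
\begin{equation}\label{ct}
\begin{split}
c_t={}&(p^a-\delta z/t)\cdot g_t''\,(p^a-\delta z/t)
+\delta(1-\delta)t^{\delta-2}\big(C_0-g+z\cdot\nabla g\big)(z/t^\delta)\\
&-\tfrac14\Delta^2g_t-\nabla g_t\cdot\nabla(V^a+W_i).
\end{split}
\end{equation}
The second line is $O(t^{-3\delta}+t^{-\delta(1+\mu)}+t^{-1-\mu})
=O(t^{\delta-2})$. We fix $C_0$ so large that $c_t\ge0$ for $i=0,1$. Note that
$\DD\beta_t=-tc_t$.

Let $F=0$ on $(-\infty,\frac12]$ and $F=1$ on $[1,\infty)$, with $F'=F_1^2$ and
$F_1\in C_0^\infty$ real. Lemma \ref{calc} in Appendix A shows that, up to
errors which it estimates, the positivity of $c_t$ passes to $F$ of these
observables. We write $\phi_t=U_i(t)\phi$, and likewise for other vectors.

\smallskip\noindent
\emph{Step 1. For $\varphi$ a Schwartz function and $\rho\ge t^\delta$,}
\begin{equation}\label{incoming}
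\|\one_{\{\beta_t>\rho\}}\varphi_t\|^2\le C_\varphi\,\rho^{-3}t^{4-3\delta}.
\end{equation}
For $t_0\le s\le t$, Lemma \ref{calc} with $\tau=s/\rho$ gives
$$\frac d{ds}(\varphi_s,F(\beta_s/\rho)\varphi_s)
\le C(s^{1-\delta}/\rho)^3\|\varphi\|_1^2 .$$
At $s=t_0$ the expectation is at most
$C\rho^{-4}\|\beta_{t_0}^2\varphi\|^2$. Integration gives \eqref{incoming}.

\smallskip\noindent
\emph{Step 2. Let $P_t=\one_{\{t\gamma_t\le t^\delta\}}$. For $\varphi$ a
Schwartz function, $\|P_t(W_1-W_0)\varphi_t\|$ is integrable.}

A dyadic partition of unity in $g_t$ gives $W_1-W_0=w_*+\sum_\rho w_\rho$,
where $\rho=2^lt^\delta\le t$, $l\ge0$. Here $w_*$ is supported in
$\{g_t\le6t^\delta\}$, and $w_\rho$ in $\{3\rho\le g_t\le12\rho\}$, except that
the last $w_\rho$ has no upper restriction. By \eqref{tidal} and
\eqref{delta},
$$|w_*|\le Ct^{-1}\ln^\kappa t,\qquad
|w_\rho|+\rho|\nabla_zw_\rho|\le Ct^{-2-\mu}\rho^2 .$$
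Put $A=t\gamma_t/\rho$, $B=\beta_t/\rho$, $Q=\one_{\{B\le1\}}$ and
$u_\lambda=e^{-\lambda g_t/\rho}w_\rho$. Since $A+B=g_t/\rho$,
$$\frac d{d\lambda}\,P_te^{\lambda A}u_\lambda e^{\lambda B}Q
=P_te^{\lambda A}[A,u_\lambda]e^{\lambda B}Q,\qquad\lambda>0 .$$
The operators $P_te^{\lambda A}$ and $e^{\lambda B}Q$ have norm at most
$e^\lambda$. Moreover $\|u_\lambda\|\le Ce^{-3\lambda}$ and
$$\|[A,u_\lambda]\|\le C(t/\rho)\sup|\nabla_zu_\lambda|
\le C(1+\lambda)e^{-3\lambda}t^{-1-\mu}.$$
Integrating over $\lambda>0$ we get $\|P_tw_\rho Q\|\le Ct^{-1-\mu}$. On
$(1-Q)\varphi_t$ we use \eqref{incoming}. The sum over $\rho$ gives
$$\|P_t(W_1-W_0)\varphi_t\|\le C\big(t^{-1}\ln^\kappa t+t^{-1-\mu}\ln t
+t^{1/2-\mu-3\delta/2}\big).$$
This is integrable, because $\kappa<-1$ and $\mu+3\delta/2>3/2$.

\smallskip\noindent
\emph{Step 3. Let $b_t=t^{1-\delta}\gamma_t$. Then
$U_{i'}(t)^*(1-F(b_t))U_i(t)$ converges strongly.}

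By Lemma \ref{calc}, for both evolutions $\DD F(b_t)=K_t+E_t$, where
$$K_t=(1-\delta)t^{-1}b_tF'(b_t)+t^{1-\delta}F_1(b_t)\,c_t\,F_1(b_t)\ge0$$
is formed with the $c_t$ of $i=0$. As a form on $\Hs^1$,
$E_t=O(t^{3-6\delta}+t^{-\delta-\mu})$, which is integrable. Hence the
expectation of $K_t$ along either orbit of $\varphi'\in\Hs^1$ has integral at
most $C\|\varphi'\|_1^2$. Now
$$\frac d{dt}\,U_{i'}^*(1-F(b_t))U_i\varphi
=U_{i'}^*\big[-K_t-E_t+i(1-F(b_t))P_t(W_{i'}-W_i)\big]\varphi_t .$$
By the Schwarz inequality and Step 2, $U_{i'}^*(1-F(b_t))U_i\varphi$ converges
in $\Hs^{-1}$ for Schwartz $\varphi$. It is bounded in $\Hs^1$ by Lemma
\ref{calc}, so it converges in $L^2$. The claim follows by density.

\smallskip\noindent
\emph{Step 4. For $\phi$ as in the statement, $F(b_t)\phi_t\to0$.}

We first show that $F(\tau\gamma_t)\phi_t\to0$ for fixed $\tau>0$. Let
$\varphi$ be a Schwartz function. The forms $U_i^*\gamma_tU_i$ increase and are
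bounded on $\Hs^1$, so $U_i^*\gamma_tU_i\varphi$ converges in $\Hs^{-1}$. Since
this is the derivative of $U_i^*g_tU_i\varphi$, we have
$\|(\gamma_t-g_t/t)\varphi_t\|_{-1}\to0$. Put $J=J_0(g_t/\eta t)$, where
$0\le J_0\le1$ is smooth, supported in $[-1,1]$ and equal to $1$ near $0$. Then
$\gamma_tJ\varphi_t-(g_t/t)J\varphi_t\to0$ in $\Hs^{-1}$.

Let $\tilde F(\lambda)=F(\lambda)/\lambda\le2$. By Lemma \ref{calc},
$\tilde F(\tau\gamma_t)$ is uniformly bounded on $\Hs^1$. Therefore
$$(J\varphi_t,F(\tau\gamma_t)J\varphi_t)
=\tau\big(\tilde F(\tau\gamma_t)J\varphi_t,\gamma_tJ\varphi_t\big)
\le2\tau\eta\|\varphi\|^2+o(1).$$
By density the last bound holds for all $\varphi\in L^2$. Since
$J\phi_t\sim\phi_t$ for every $\eta$, we get $F(\tau\gamma_t)\phi_t\to0$.

Now take $\tau=T^{1-\delta}$ and $\varphi\in\Hs^1$. By Lemma \ref{calc}, for
$t\ge T$,
$$(\varphi_T,F(b_T)\varphi_T)\le(\varphi_t,F(\tau\gamma_t)\varphi_t)
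+CT^{4-6\delta}\|\varphi\|_1^2 .$$
As $t\to\infty$, the first term on the right has upper limit at most
$\|\varphi-\phi\|^2$. Letting $T\to\infty$ and then $\varphi\to\phi$ proves
Step 4.

Steps 3 and 4 give the Proposition.
\end{proof}

\subsection{The Dollard phases}

\begin{proof}[Proof of Theorem \ref{moller}]
One has $U_0(t)=U^{ext}(t)\otimes e^{-i(t-t_0)H^a}$, with $U^{ext}$ generated
by $\frac12p_a^2+W_0$. On $L^2(X_a)$, $d=\dim X_a$, put
$$(L_tf)(x_a)=t^{-d/2}e^{ix_a^2/2t}f(x_a/t),\qquad
\Theta_t(u)=\int_{t_0}^tW_0(s,su)\,ds .$$
Recall that $e^{-itp_a^2/2}f\sim L_t\hat f$, with $\hat f$ the Fourier
transform times a constant phase. The function $f(t)=L_t^{-1}U^{ext}(t)f$
solves
$$i\partial_tf(t)=\big(-\Delta_u/2t^2+W_0(t,tu)\big)f(t).$$
All $u$-derivatives of $W_0(t,tu)$ are $O(t^{-\mu})$. For Schwartz $f$, the
norms of $\Delta_uf(t)$ and $\Delta_ue^{-i\Theta_t}f$ are therefore
$O(t^{2-2\mu})$. Since $2\mu>1$, Cook's argument shows that
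$e^{i\Theta_t}L_t^{-1}U^{ext}(t)$ and its inverse converge strongly.

Say that an orbit \emph{has velocity in $\KK$} if the distribution of $x/t$
concentrates in every neighbourhood of $\KK$. By Lemma \ref{sep} and
Proposition \ref{key}, the orbits of $U$, $U_1$ and $U_0$ with velocity in
$\KK$ are the same up to $\sim$. (For one cluster the three generators
coincide.) For $U$ they are the orbits of $\Ran\one_\KK(P^+)$. For $U_0$, by
(V), they are up to $\sim$ the convergent sums of orbits
\begin{equation}\label{orb}
L_te^{-i\Theta_t}f\otimes e^{-itE}\eta,\qquad f\in L^2(\KK),\quad
H^a\eta=E\eta .
\end{equation}

Let $x=tu+z$, with $u\in\KK$ and $z$ bounded. For large $t$, $\vartheta_t$
vanishes on the pairs inside a cluster. On the other pairs,
$$\vartheta_t(x_i-x_k)=\int_0^tv_l\big(s(u_i-u_k)\big)\,ds+O(t^{-\mu}).$$
Thus $\sum_{i<k}\vartheta_t=\Theta_t(u)+\Theta^0(u)+o(1)$, with $\Theta^0$
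independent of $t$. The orbits \eqref{orb} therefore agree, up to $\sim$, with
the orbits $\Lambda_te^{-itH_a}(f'\otimes\eta)$, $\hat f'\in L^2(\KK)$.

Since $\KK$ is arbitrary and $X_a\setminus Z_a$ has measure zero, $\Omega_+^a$
exists and has range $\Ran\one_{Z_a}(P^+)$. This proves 1) and 2). At the same
points $x$ one has $\vartheta_{t+s}-\vartheta_t\to0$ for every pair. Hence
$(\Lambda_{t+s}-\Lambda_t)e^{-itH_a}\to0$ strongly on $\HH_a$, which gives 3).
\end{proof}

\section{Heisenberg asymptotic fields}

Let $\psi$ be a canonical Bose ($\varsigma=1$) or Fermi ($\varsigma=-1$) field
on the Fock space $\FF=\bigoplus_N\FF_N$, with vacuum $\Psi_0$, and let
$$H=\tfrac12\int\nabla\psi^*\cdot\nabla\psi\,dx
+\tfrac12\iint v(x-y)\,\psi^*(x)\psi^*(y)\psi(y)\psi(x)\,dx\,dy .$$
Let $\mathfrak h_n\subset\FF_n$ be the closed span of the states whose internal
wave function is an eigenvector of the internal Hamiltonian; in particular
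$\mathfrak h_1=\FF_1$. As in the usual treatment of composite particles
\cite{Ha,Sa}, for $f\in\mathfrak h_n$ we put
$$\psi^*(f)=(n!)^{-1/2}\int f(x_1,\dots,x_n)\,\psi^*(x_1)\cdots\psi^*(x_n)\,dx,
\qquad \psi(f)=\psi^*(f)^*,$$
and $f_t=U(t)f$. With $\psi^\#$ standing for $\psi$ or $\psi^*$, the modified
LSZ fields are
\begin{equation}\label{LSZ}
\psi^\#_t(f)=U(t)^*\Lambda_t\,\psi^\#(f_t)\,\Lambda_t^*U(t).
\end{equation}
The correction is the same for all $f$. It consists in the substitution
$$\psi(x)\ \longmapsto\ \Lambda_t\psi(x)\Lambda_t^*
=\exp\Big(i\int\vartheta_t(x-y)\,\psi^*(y)\psi(y)\,dy\Big)\psi(x).$$

\begin{Theorem}\label{fields}
Let $v$ be as in Theorem \ref{moller}, $f\in\mathfrak h_n$ and
$f'\in\mathfrak h_{n'}$.

\noindent 1) The limits
$\psi^\#_{out/in}(f)=\slim_{t\to\pm\infty}\psi_t^\#(f)$ exist on every $\FF_N$.

\noindent 2) They are canonical: for $as=out,in$,
$$\psi_{as}(f)\psi_{as}^*(f')-\varsigma^{nn'}\psi_{as}^*(f')\psi_{as}(f)
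=(f,f'),\qquad
\psi^*_{as}(f)\psi^*_{as}(f')=\varsigma^{nn'}\psi^*_{as}(f')\psi^*_{as}(f).$$
Moreover $\psi_{as}(f)\Psi_0=0$, and $\Psi_0$ is cyclic in $\FF$ for the
$\psi^*_{as}$.

\noindent 3) They are free: $U(s)\psi^*_{as}(f)U(s)^*=\psi^*_{as}(f_s)$. Thus,
if $\alpha$ labels an orthonormal basis of bound states, with $n_\alpha\geq1$
constituents and internal energy $E_\alpha$,
$$H=\sum_\alpha\int\Big(E_\alpha+\frac{p^2}{2n_\alpha}\Big)
\psi^*_{\alpha,as}(p)\,\psi_{\alpha,as}(p)\,dp .$$

\noindent 4) There is a unique unitary $S_H$ with $S_H\Psi_0=\Psi_0$ and
$S_H\psi^\#_{in}=\psi^\#_{out}S_H$. It commutes with $U(t)$.
\end{Theorem}

\begin{proof}
On $\FF_N$ the operators \eqref{LSZ} are bounded by $C_N\|f\|$, uniformly in
$t$. Let $f^j\in\mathfrak h_{n_j}$, $j=1,\dots,l$, and let $a$ be the partition
of $N=\sum n_j$ into consecutive blocks of these sizes. The
(anti)symmetrizer $\Pi$ commutes with $U(t)$ and $\Lambda_t$. With
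$c^2=N!/\prod n_j!$, Theorem \ref{moller} gives
\begin{equation}\label{states}
\psi_t^*(f^1)\cdots\psi_t^*(f^l)\Psi_0\ \longrightarrow\
c\,\Pi\,\Omega^a_+(f^1\otimes\cdots\otimes f^l)=:\Psi(f^1,\dots,f^l).
\end{equation}
These vectors are total in $\FF_N$. Indeed, $\HH_a$ is the tensor product of
the corresponding spaces of the clusters, and $\Pi\Omega^a_+$ depends only on
the part of a vector which is (anti)symmetric in each cluster, so that Theorem
\ref{moller}, 2) applies. By uniform boundedness,
$$\psi_t^*(f)\Psi(f^1,\dots,f^l)\to\Psi(f,f^1,\dots,f^l),$$
and the creation operators converge.

For the annihilation operators we claim that
\begin{equation}\label{wick}
\psi(f_t)\,\psi^*(f^1_t)\cdots\psi^*(f^l_t)\Psi_0\sim
\sum_j\varsigma^{\,n(n_1+\dots+n_{j-1})}(f,f^j)
\prod_{k\ne j}\psi^*(f^k_t)\Psi_0 .
\end{equation}
Both sides are uniformly bounded linear functions of
$f^1\otimes\dots\otimes f^l$. We may therefore assume that the $f^j$ have
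disjoint compact supports in the centre of mass velocity. Up to an error which
is arbitrarily small for large $t$, each of $f_t,f^j_t$ may be replaced by a
function with the following properties. It is bounded by $Ct^{-3/2}$, it is
supported in configurations of diameter at most $R$, and its centre of mass
lies in $t$ times a compact set. For the $f^j_t$ these sets are disjoint.

For large $t$, the $n$ annihilated particles must then come from a single
factor $f_t^j$. If $n_j=n$, one gets the corresponding term of \eqref{wick}. If
$n_j>n$, one gets the partial contraction
$\int\overline{f_t(x)}f^j_t(x,x')\,dx$. This is $O(t^{-3})$ and is supported in
a set of measure $O(t^3)$, so its norm tends to zero. This proves
\eqref{wick}.

Apply $U(t)^*\Lambda_t$ to \eqref{wick} and use \eqref{states}. It follows that
$\psi_t(f)$ converges on the vectors $\Psi(f^1,\dots,f^l)$, and that its limit
acts on them as a Fock annihilation operator. This proves 1) and 2). By Theorem
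\ref{moller}, 3), $U(s)\Psi(f^1,\dots,f^l)=\Psi(f_s^1,\dots,f_s^l)$, which
gives 3). Finally, 4) follows from 2) and 3), the $in$ and $out$ fields being
two Fock representations with the same vacuum and the same free evolution.
\end{proof}

\noindent{\bf Remark 1.} For $v=e^2/4\pi|x|$, the phase $\vartheta_t(tu)$
equals $e^2\ln t/4\pi|u|$ plus a function of $u$, up to $o(1)$. In the
repulsive case one thus recovers the fields of \cite{MS}, up to conjugation by
a function of the asymptotic momenta. In \eqref{Lambda} the velocities are read
from the positions, $x/t$, rather than from the momenta. This is why the
formula remains valid for the constituents of a bound state.

\section{An additional channel at the critical decay}

Consider three particles of unit mass. With $x=x_1-x_2=r\omega$, $|\omega|=1$,
and $y=x_3-(x_1+x_2)/2$, the internal Hamiltonian is
$$H=-\Delta_x-\tfrac34\Delta_y+v_{12}(x)+v_{13}(y-x/2)+v_{23}(y+x/2).$$
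In this section $m\in\{1,2\}$, $\mu=\mu_m$, $\delta=2/(2+\mu)$ and
$\sigma=1/\delta$. The definition of $\mu_m$ reads
\begin{equation}\label{crit}
m(1-\delta)=1-\mu .
\end{equation}

\begin{Theorem}\label{counter}
For some $\kappa<\infty$ there are smooth potentials
$v_{ik}\in\VV(\mu_m,\kappa)$, radial if $m=1$ and all equal if $m=2$, a
nonempty open set $\OO\subset\R^3\times S^2$ of points $(u,\omega)$, and an
isometry $\Omega:L^2(\OO)\to L^2(\R^6)$, such that:

\noindent 1) $U(s)\,\Omega=\Omega\,e^{-isu^2/3}$;

\noindent 2) for $\|f\|=1$ and $\epsilon>0$, the probability of
\begin{equation}\label{region}
t^{\delta-\epsilon}\le|x|\le t^{\delta+\epsilon},\qquad t\le|y|\le2t
\end{equation}
in the state $U(t)\Omega f$ tends to $1$ as $t\to\infty$;

\noindent 3) if $m=2$, the symmetric and the antisymmetric part of $\Omega f$
both have norm $\|f\|/\sqrt6$.
\end{Theorem}

In a state of freely moving bound clusters, with or without Dollard phases,
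each distance $|x_i-x_k|$ is asymptotically either bounded or of order $t$. For
small $\epsilon$ the probability of \eqref{region} then tends to zero. Hence
$\Ran\Omega$ is orthogonal to all the usual channels, and \emph{asymptotic
completeness fails}. For $m=2$, part 3) gives nonzero vectors of $\FF_3$ which
are asymptotically orthogonal to all the vectors
$\psi_t^*(f^1)\cdots\psi_t^*(f^l)\Psi_0$. So Theorem \ref{fields} fails, for
both statistics. The potentials belong to $\VV(\mu',0)$ for every $\mu'<\mu_m$.

As in Yafaev's examples \cite{Ya2}, the pair follows adiabatically a state
which is held by the field of the third particle, and which moves outwards as
this field decreases. What allows us to go beyond $\mu=1/2$ is the choice of
that state. The pair potential has a sequence of wells, each carrying a level
very close to zero energy, and the pair tunnels from each level to the next.

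\subsection{A chain of wells at zero energy}

Let $K$ be a large number, to be fixed at the end. For large $r$, with
$s=\ln r$, put
\begin{equation}\label{V0}
V_0(r)=-r^{-\mu}\Big(\sin^2\pi s+\sum_k\tau_k\,b(s-k)\Big)
+8K\,r^{-\sigma}\ln s .
\end{equation}
Here $0\le\tau_k\le1$, and $b\in C_0^\infty(\frac13,\frac23)$ is nonnegative
and not zero. Then $|V_0^{(l)}|\le C_lr^{-\mu-l}$. For large integers $k$,
$V_0\geq0$ on a short interval $B_k$ around $e^k$ (a barrier), and $V_0<0$
between the barriers. We put
$$h_0=-\frac{d^2}{dr^2}+V_0,\qquad T_k=e^{\sigma k},\qquad
I_k=[e^k,e^{k+1}],\qquad J_k=B_k\cup I_k\cup B_{k+1}.$$
We write $A\lesssim B$ if $A\le Ck^cB$, where \emph{$c$ does not depend on
$K$}, although $C$ may. We write $A\approx B$ if $A\lesssim B\lesssim A$, and
$A\asymp B$ if the ratio is bounded above and below.

\begin{Lemma}\label{wells}
The $\tau_k$ can be chosen so that, for large $k$, there are real functions
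$\phi_k\in C_0^\infty(J_k)$, real numbers $\nu_k$, and linear maps $R_k$ from
$L^2(J_k)$ to $\Hs^2$ functions supported in $J_k$, such that:

\noindent i) $\|\phi_k-\phi_k^0\|\lesssim k^{-2K}$, for a unit vector
$\phi_k^0$ supported in $I_k$;

\noindent ii) $h_0\phi_k=f_k^-+f_k^+$, where
$\supp f_k^\pm\subset I_{k\pm1}$, $\|f_k^\pm\|\lesssim k^{-4K}/T_k$ and
$$(\phi_{k+1},f_k^+)=(\phi_k,f_{k+1}^-)=\nu_k,\qquad
|\nu_k|\approx k^{-4K}/T_k;$$

\noindent iii) $\|R_kf\|\lesssim T_k\|f\|$, and
$$\|h_0R_kf-f+(\phi_k,f)\phi_k\|\lesssim
k^{-2K}\|f\|+\|f\|_{L^2(J_k\setminus I_k)} .$$
\end{Lemma}

The proof is given in Appendix B. By ii) there is a $c_0$, independent of $K$,
such that with $L=4K-c_0$ and $V_1(r)=r^{-\sigma}(\ln r)^{-L}$,
\begin{equation}\label{nu}
V_1(e^k)\lesssim|\nu_k|\le Ck^{-1}V_1(e^k).
\end{equation}
We take $K\ge c_0$, so that $L\ge2K$. The pair potential is $V=V_0+V_1$,
continued smoothly so as to vanish near $r=0$.

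\subsection{The adiabatic state}

For small $q>0$ let $h(q)=h_0+V_1+qr^m$. Let $n=n(q)$ be the first large
integer with $qe^{mn}\ge V_1(e^n)$, and put
$$\Delta=V_1(e^n)=n^{-L}/T_n,\qquad \dd=q\,\frac d{dq}.$$
In estimates which do not involve $k$, the symbol $\lesssim$ refers to powers
of $n$.

\begin{Proposition}\label{adia}
There are a real $\lambda(q)$ and functions $\varphi^0(q),\varphi^1(q)$ of $r$,
smooth in $q$ and vanishing near $r=0$, such that
$|\,\|\varphi^0\|-1|\lesssim n^{-2K}$ and, for $0\le l\le2$, $-2\le p\le5$,
\begin{gather}
|\dd^l\lambda|\lesssim\Delta,\qquad
\|r^p\dd^l\varphi^0\|+\Delta\|r^p\dd^l\varphi^1\|\lesssim e^{pn},\label{size}\\
\|(h(q)-\lambda)\varphi^0\|\lesssim n^{-2K}\Delta,\qquad
\|(h(q)-\lambda)\varphi^1-\dd\varphi^0\|\lesssim n^{-2K}.\label{quasi}
\end{gather}
\end{Proposition}

\begin{proof}
\emph{Reduction to a Jacobi matrix.} This is in the spirit of the interaction
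matrix of Helffer and Sj\"ostrand \cite{HSj}. For $k\ge k_0$, with $k_0$ large,
put $d_k=(\phi_k,(V_1+qr^m)\phi_k)$. Then $d_k\asymp V_1(e^k)+qe^{mk}$, and
\begin{equation}\label{dk}
C^{-1}\Delta\,e^{|k-n|}\le d_k\le C\Delta\,e^{2|k-n|},
\end{equation}
with constants independent of $K$. Define
$$\tilde\phi_k=\phi_k-\chi_k,\qquad
\chi_k=R_{k+1}f_k^++R_{k-1}f_k^-+R_k\big((V_1+qr^m)\phi_k\big).$$
Lemma \ref{wells} gives $\|\dd^l\chi_k\|\lesssim T_kd_k$. It also shows that
$h_0\chi_k$ removes from $h(q)\phi_k$ everything except
$\nu_{k-1}\phi_{k-1}+d_k\phi_k+\nu_k\phi_{k+1}$, up to an error
$\lesssim k^{-2K}d_k$. On the support of $\chi_k$ one has
$V_1+qr^m\le Cd_k$. Therefore
$$\|h(q)\tilde\phi_k-\nu_{k-1}\tilde\phi_{k-1}-d_k\tilde\phi_k
-\nu_k\tilde\phi_{k+1}\|\lesssim d_k\,(k^{-2K}+T_kd_k).$$
For $k=k_0$ we drop the term $\nu_{k-1}\tilde\phi_{k-1}$, which only changes
the constant. By \eqref{dk}, and with $\lesssim$ now referring to $n$,
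\begin{equation}\label{err}
\begin{gathered}
\|h(q)\tilde\phi_k-\nu_{k-1}\tilde\phi_{k-1}-d_k\tilde\phi_k
-\nu_k\tilde\phi_{k+1}\|\lesssim n^{-2K}\Delta\,e^{7|k-n|},\\
\|\dd^l\chi_k\|\lesssim n^{-2K}e^{5|k-n|}.
\end{gathered}
\end{equation}

Let $A=D+B$ be the Jacobi matrix on $\ell^2(k\ge k_0)$ with diagonal part
$D=(d_k)$ and off-diagonal entries $\nu_k$. By \eqref{nu} we can choose $k_0$
so that $D/2\le A\le2D$, and so that $\|wB\xi\|\le\frac14\|wD\xi\|$ for all
sequences $\xi$ and all positive weights $w$ with
$e^{-11}\le w_{k+1}/w_k\le e^{11}$.

\smallskip\noindent
\emph{The gap.} The spectrum of $A$ is discrete and simple. Let
$\lambda<\lambda+\Gamma$ be the two lowest eigenvalues, with real normalized
eigenvectors $c,c'$. By the min-max principle, $\lambda+\Gamma\le C\Delta$. By
\eqref{dk}, every unit vector $\xi$ in the span of $c,c'$ has at least half of
its mass in $|k-n|\le n_0$, with $n_0$ independent of $K$. For these $k$ one has
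$|\nu_k|\gtrsim\Delta$. Summation by parts gives
$$\nu_n(c_nc'_{n+1}-c_{n+1}c'_n)=\Gamma\sum_{k\le n}c_kc'_k .$$
The determinant on the left is thus $\lesssim\Gamma/\Delta$, and we can choose
$\xi$ with $|\xi_n|+|\xi_{n+1}|\lesssim(\Gamma/\Delta)^{1/2}$. Since
$\|(A-\lambda)\xi\|\le\Gamma$, $n_0$ steps of the three-term recursion give
$|\xi_k|\lesssim(\Gamma/\Delta)^{1/2}$ for all $|k-n|\le n_0$. Hence
$\Gamma\gtrsim\Delta$.

\smallskip\noindent
\emph{Localization.} Put $w_k=e^{11|k-n|}$ and
$\tn\xi=\Delta^{-1}\|wD\xi\|$. By \eqref{dk},
$\lambda\|w\xi\|\le\frac14\|wD\xi\|+C\Delta\|\xi\|$. Working first with bounded
truncations of $w$, we obtain
$\|wD\xi\|\le2\|w(A-\lambda)\xi\|+C\Delta\|\xi\|$. Together with the gap, this
gives
\begin{equation}\label{apriori}
\tn\xi\lesssim\Delta^{-1}\|w(A-\lambda)\xi\|+|(c,\xi)| .
\end{equation}

By analytic perturbation theory, $\lambda$ and $c$ (with $c_{k_0}>0$) are
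smooth in $q$. Since $(c,\dd c)=0$, there is a unique $c^1\perp c$ with
$(A-\lambda)c^1=\dd c$. We differentiate the equations
$$(A-\lambda)c=0,\quad (c,c)=1,\quad (A-\lambda)c^1=\dd c,\quad (c,c^1)=0,$$
and note that $\dd^lA$ is diagonal and lies between $0$ and $D$ for $l\geq1$.
Induction with \eqref{apriori} gives, for $l\le3$,
$|\dd^l\lambda|\lesssim\Delta$ and $\tn{\dd^lc}\lesssim1$. For $l\le2$ it then
gives $\tn{\dd^lc^1}\lesssim\Delta^{-1}$.

Finally, put $\varphi^0=\sum c_k\tilde\phi_k$ and
$\varphi^1=\sum c^1_k\tilde\phi_k$. We have
$\sum e^{10|k-n|}|\xi_k|\le C\tn\xi$, and $r\asymp e^k$ on the support of
$\tilde\phi_k$. All the assertions now follow from \eqref{err} and Lemma
\ref{wells}, i).
\end{proof}

\subsection{The three-body channel}

\begin{proof}[Proof of Theorem \ref{counter}]
Let $W$ be smooth, zero near $r=0$, and equal for large $r$ to
$$W(r)=-r^{-\mu}\ln^\kappa r,\qquad \kappa=(m+\mu)(K+L)-L .$$
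For $m=1$ take $v_{12}=V(r)$, $v_{23}=W(r)$ and $v_{13}=0$. For $m=2$ take all
three potentials equal to
$$v(r\omega)=\zeta_1(\omega)V(r)+\zeta_2(\omega)W(r).$$
Here $\zeta_1,\zeta_2$ are smooth and even, they have disjoint supports, and
$\zeta_i=1$ within an angle $\pi/6$ of the $i$-th coordinate vector
$\mathbf e_i$. Let $\OO$ consist of the $(u,\omega)$ with $1<|u|<2$, with
$\omega$ within an angle $\pi/12$ of $\mathbf e_1$, and with $u$ within an
angle $\pi/12$ of $\mathbf e_m$.

For $(u,\omega)\in\OO$, $y=tu$ and $t$ large, one has $v_{12}=V(r)$ and
\begin{equation}\label{taylor}
\begin{gathered}
v_{13}+v_{23}=mW(t|u|)+q\,r^m+\mathcal R,\\
|\mathcal R|\le t^{-\mu+o(1)}(r/t)^{m+1}+C(r/t)^5 .
\end{gathered}
\end{equation}
This is Taylor's formula for $r\le ct$, and it is trivial for $r\geq ct$. If
$\theta$ is the angle between $u$ and $\omega$, then
$$q=\tfrac12W'\cos\theta\quad(m=1),\qquad
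q=\tfrac14\big(W''\cos^2\theta+|y|^{-1}W'\sin^2\theta\big)\quad(m=2).$$
In the first case $\cos\theta\ge\sqrt3/2$. In the second
$\cos^2\theta\le1/4$, so that $\sin^2\theta-(1+\mu)\cos^2\theta>1/4$. In both
cases $q>0$ and $q\asymp t^{-m-\mu}\ln^\kappa t$. The derivatives of $\ln q$
with respect to $\ln t,u,\omega$ are bounded. By \eqref{crit},
$m+\mu=1+m\delta$. The definitions of $n$ and $\kappa$ then give
\begin{equation}\label{scales}
n\asymp\ln t,\qquad T_n\asymp t\,n^{-K-L},\qquad t\Delta\asymp n^K,\qquad
e^n=t^{\delta+o(1)} .
\end{equation}

Put $\varphi=\varphi^0+i(\dot q/q)\varphi^1$; the second term is the usual
first adiabatic correction \cite{Ka}. Then
$$(i\partial_t+\lambda-h(q))\varphi
=i\frac{\dot q}q\big(\dd\varphi^0-(h(q)-\lambda)\varphi^1\big)
-(h(q)-\lambda)\varphi^0-\partial_t\Big(\frac{\dot q}q\,\varphi^1\Big).$$
By \eqref{size}, \eqref{quasi} and \eqref{scales}, its norm is
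$$\lesssim t^{-1}n^{-2K}+\Delta n^{-2K}+t^{-2}\Delta^{-1}
\lesssim t^{-1}n^{-K}.$$
The powers of $n$ hidden in $\lesssim$ do not depend on $K$. We now fix $K$ so
large that this norm is $O(t^{-1}\ln^{-2}t)$ and that $\|\varphi\|\to1$,
uniformly on $\OO$.

For $f\in C_0^\infty(\OO)$ define
\begin{gather*}
\Xi(t,u,\omega,r)=f(u,\omega)\,
\exp\Big(-i\int_{t_0}^t\big(mW(s|u|)+\lambda(q(s,u,\omega))\big)ds\Big)\varphi,\\
\Psi_f(t,x,y)=t^{-3/2}e^{iy^2/3t}\,r^{-1}\,\Xi(t,y/t,\omega,r).
\end{gather*}
Then $\Psi_f(t)\in\Hs^2$ and $\|\Psi_f(t)\|\to\|f\|$. With the norms on the
right taken in $L^2(du\,d\omega\,dr)$,
$$\|(i\partial_t-H)\Psi_f\|\le Ct^{-1}\ln^{-2}t+\|r^{-2}\Delta_\omega\Xi\|
+t^{-2}\|\Delta_u\Xi\|+\|\mathcal R\,\Xi\| .$$
By \eqref{size} and \eqref{scales}, the first two $\omega$-derivatives of the
phase are at most $t^{o(1)}$, and its first two $u$-derivatives are at most
$t^{1-\mu+o(1)}$. Using also \eqref{taylor} and \eqref{crit}, the last three
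terms are bounded respectively by
$$t^{-2\delta+o(1)},\qquad t^{-2\mu+o(1)},\qquad
t^{-1-(1-\delta)+o(1)}+t^{-5(1-\delta)+o(1)} .$$
They are integrable, because $\mu>1/2$ and $1/2<\delta<4/5$. Hence
$\Omega f=\lim U(t)^*\Psi_f(t)$ exists, and $\Omega$ extends to an isometry.

The same bounds give $\|\partial_t\Xi\|\to0$ and $\|\nabla_u\Xi\|=o(t)$.
Therefore $\Psi_f(t+s)\sim\Psi_{f'}(t)$ with $f'=e^{-isu^2/3}f$, which proves
1). Part 2) follows from \eqref{size} with $p=\pm1$. Finally, the six
permutations of $\Psi_f(t)$ are asymptotically supported in disjoint regions,
distinguished by the pair which is close and by the sign of the first component
of its relative position. For $m=2$ the permutations commute with $H$, so the
six permutations of $\Omega f$ are orthogonal. This gives 3).
\end{proof}

\noindent{\bf Remark 2.} The new channel has a unitary asymptotic dynamics, as
in the general scheme of \cite{MS}. It is the free motion of the third particle
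relative to a pair of zero internal energy. That pair is not in a bound state,
however, and it carries the direction $\omega$ as an additional conserved
asymptotic variable.

\medskip
\noindent{\bf Remark 3.} The potential used for $m=2$ is not rotation
invariant. We do not know whether a radial counterexample for identical
particles exists in the whole range $\mu<\mu_2$.

\appendix
\section{Functions of the propagation observables}

We use the notation of Section 2.3. For a smooth function $E$ with
$E'(s)=\int e^{i\lambda s}\widehat{E'}(\lambda)\,d\lambda$, put
$$dE(A)[B]=\int d\lambda\,\widehat{E'}(\lambda)\int_0^1ds\;
e^{is\lambda A}Be^{i(1-s)\lambda A}.$$
By Duhamel's formula, $\DD E(A)=dE(A)[\DD A]$ and $[p,E(A)]=dE(A)[[p,A]]$.

\begin{Lemma}\label{calc}
Let $0<\tau\le t^\delta$, $\eps=\tau t^{-\delta}$, and let $A=\tau\gamma_t$ or
$A=\tau\beta_t/t$. Uniformly in $t$ and $\tau$:

\noindent i) $e^{i\lambda A}$ has norm at most $C\langle\lambda\rangle^C$ on
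$\Hs^{\pm1}$, and $E(A)$ is bounded on $\Hs^1$ if $E'$ and all its derivatives
are integrable;

\noindent ii) as forms on $\Hs^1$,
$dF(A)[\tau c_t]=F_1(A)\,\tau c_t\,F_1(A)+O(\eps^3)$.
\end{Lemma}

\begin{proof}
Say that a function is $O_\delta(\varrho)$ if its derivatives of order
$l\geq0$ are $O(\varrho\,t^{-\delta l})$. Then
$A=\frac12(\xi\cdot p+p\cdot\xi)+\zeta$, where
$\xi=\pm\tau\nabla g_t=O_\delta(\tau)$ and $\nabla\zeta=O_\delta(\eps)$.

i) The operator $e^{i\lambda A}$ is the composition with the flow of $\xi$,
multiplied by the square root of the Jacobian and by the phase
$\exp i\int\zeta$. After a dilation by $t^\delta$, this flow is that of
$\pm\nabla g$ at time $\eps\lambda$. It is enough to show that the differential
of the flow of $\nabla g$ grows polynomially, since the gradients of the
logarithm of the Jacobian and of the phase then do so as well.

Along a nonconstant orbit of $\nabla g$, $M$ is bounded below and
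$\dot M\asymp\Phi'(M)>0$. Hence
$$\|g''\|\le C\big(\Phi''(M)+\Phi'(M)/M\big)
\le C\frac d{d\lambda}\ln\big(M\,\Phi'(M)\big).$$
Since $\Phi'\ge0$ and $\Phi'''$ is bounded, $\Phi''\le C\sqrt{\Phi'}$. So $M$
and $\Phi'(M)^{-1/2}$ are Lipschitz functions of $\lambda$, bounded below by a
positive constant. It follows that $\int\|g''\|\,d\lambda\le C\ln(2+\ell)$ over
any interval of length $\ell$, and Gronwall's inequality gives the polynomial
bound. The statement on $E(A)$ follows, because $[p,A]$ is uniformly bounded
from $\Hs^1$ to $L^2$.

ii) By \eqref{ct}, $B=\tau c_t$ is a second order differential operator with
coefficients $O_\delta(\eps)$. Here we use that $g''(z)z$ has compact support,
and that $\nabla g_t\cdot\nabla V^a$ involves $v(x_i-x_k)$ only for
$|x_i-x_k|\ge ct^\delta$. Commutation with $A$ preserves the order and gains a
factor $\eps$. Thus $[A,[A,B]]=O(\eps^3)$ as a form on $\Hs^1$.

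Both $dF(A)[B]$ and $F_1(A)BF_1(A)$ are integrals of
$$e^{i\lambda_1A}Be^{i\lambda_2A}
=e^{i\lambda A/2}\big(e^{isA}Be^{-isA}\big)e^{i\lambda A/2},\qquad
\lambda=\lambda_1+\lambda_2,\quad s=\tfrac12(\lambda_1-\lambda_2),$$
against a complex measure with finite moments. Both measures are even in $s$,
and both have the marginal $\widehat{F'}(\lambda)\,d\lambda$. Expand the
bracket to second order in $s$. The terms of order zero agree, those of order
one vanish, and by i) the remainders are $O(\eps^3)$.
\end{proof}

\section{Zero energy solutions in the wells}

We prove Lemma \ref{wells}. The barriers do not depend on the $\tau_k$, and on
$J_k$ the potential depends only on $\tau_k$. By Weyl's law, the number of
negative Dirichlet eigenvalues of $h_0$ on $J_k$ is asymptotic to
$\pi^{-1}\int_{J_k}\sqrt{(V_0)_-}\,dr$. For large $k$ it is therefore larger at
$\tau_k=1$ than at $\tau_k=0$. By continuity we can choose $\tau_k$ so that $0$
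is a Dirichlet eigenvalue. Let $u=u_k$ be a real normalized eigenfunction.

We use the variable $\xi=(r-e^k)/\sqrt{T_k}$, with norms taken in $L^2(d\xi)$.
Then $T_kh_0=-d^2/d\xi^2+Y$, with $Y=T_kV_0$. Since $2\sigma=2+\mu$,
$$Y=a-\pi^2\xi^2+O(e^{-ck}),\qquad a=8K\ln k,$$
for $|\xi|\le k$, together with two derivatives. The same holds near $e^{k+1}$,
after a fixed dilation. Each half of each barrier thus has length
$\asymp\sqrt a$ and action $\int\sqrt Y\,d\xi=2K\ln k+o(1)$.

\medskip\noindent
{\bf a) The well.} \emph{For a real solution of $\phi''=Y\phi$, the size of the
Cauchy data at either end of the well and the $L^2$ norm over the well are
comparable in the sense of $\approx$.}

Let $Q=-Y$, and let $d$ be the $\xi$-distance to $\{e^k,e^{k+1}\}$. For
$d\ge a^{2/3}$ one has $Q\asymp d^2$, $|Q'|\le Cd$ and $|Q''|\le C$. There we
use the Liouville--Green variables $w=Q^{1/4}\phi$ and
$\eta=\int\sqrt Q\,d\xi$. They satisfy $w_{\eta\eta}+w=\varrho\,w$, with
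$$\int|\varrho|\,d\eta=\int\big|Q^{-1/4}(Q^{-1/4})''\big|\,d\xi
\le C\int d^{-3}\,d\xi\le C .$$
So $w^2+w_\eta^2$ is constant up to a bounded factor. Also
$\int Q^{-1/2}d\xi\le Ck$, which bounds $\int\phi^2d\xi$.

On the two remaining pieces of the well, $Q$ is monotone and
$0\le Q\le Ca^{4/3}$. The function $\mathcal E=\phi'^2+(1+Q)\phi^2$ satisfies
$|\mathcal E'|\le(1+|Q'|/(1+Q))\,\mathcal E$. It therefore changes by a factor
at most $Ca^{4/3}e^{a^{2/3}}=k^{o(1)}$. This compares the two sets of Cauchy
data and bounds the $L^2$ norm by them. Conversely, the equation and the
Sobolev inequality on a unit interval bound the Cauchy data by $Ca\|\phi\|$.

\medskip\noindent
{\bf b) The barriers.} Run through a barrier in either direction, starting with
data $\phi,\phi'\ge0$, not both zero. They remain nonnegative. With
$P=\sqrt{1+Y}$ and $Z=P\phi+\phi'$, one has
$$Z'=PZ+(P'-1)\phi,\qquad 0\le\phi\le Z/P .$$
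Moreover $0\le P-\sqrt Y\le1$ and $\int(1+|P'|)P^{-1}d\xi=O(\sqrt a)$. Hence
$Z$ grows by the factor $k^{o(1)}\exp\int\sqrt Y\,d\xi$.

Let $\rho(\xi)$ be the action between $\xi$ and the well, with $\rho=0$ in the
well. Apply the last estimate to $u$, starting from the ends of $J_k$. Together
with a) and $\|u\|=1$, it gives
\begin{equation}\label{ubar}
|u|+|u'|\approx e^{-\rho}\qquad\text{on both barriers.}
\end{equation}
By convexity, $|u|$ at an end of the well is at least the value of $|u|+|u'|$
one unit inside the barrier. Hence $|u|\approx1$ at the ends of the well.

Choose a second solution $\tilde u$, with $u\tilde u'-u'\tilde u=1$ and with
Cauchy data orthogonal to those of $u$ at one end of the well. By a), its $L^2$
norm over the well is $\lesssim1$. The growth estimate, applied from the well
outwards to the data $(1,0)$ and $(0,1)$, gives $|\tilde u|\lesssim e^\rho$ on
the barriers.

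\medskip\noindent
{\bf c) Proof of i) and ii).} Let $\theta_k$ be a smooth cutoff, supported in
the interior of $J_k$ and equal to $1$ except within $\xi$-distance $1$ of its
ends. Put $\phi_k=\theta_ku_k$, and let $f_k^\pm$ be the two parts of
$[h_0,\theta_k]u_k$. One has $e^{-\rho}\approx k^{-2K}$ at the ends of $I_k$,
and $e^{-\rho}\approx k^{-4K}$ near the ends of $J_k$. So \eqref{ubar} gives
i), with $\phi_k^0$ proportional to $\one_{I_k}u_k$, and the bound on
$f_k^\pm$.

Return for a moment to the variable $r$. Integration by parts shows that both
scalar products in ii) equal the Wronskian
$\nu_k=u_k'u_{k+1}-u_ku_{k+1}'$, which is constant on $B_{k+1}$. At the right
end of $B_{k+1}$ one has $u_k=0$, $|u_k'|\approx k^{-4K}T_k^{-3/4}$ and
$|u_{k+1}|\approx T_k^{-1/4}$. Hence $|\nu_k|\approx k^{-4K}/T_k$.

\medskip\noindent
{\bf d) Proof of iii).} Put $f_1=\one_{I_k}f-(\phi_k^0,f)\phi_k^0$. Then
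$f_1\perp u$, and by i)
$$\|f_1-f+(\phi_k,f)\phi_k\|\lesssim
k^{-2K}\|f\|+\|f\|_{L^2(J_k\setminus I_k)} .$$
With $\xi_0$ a point of the well, the function
$$w(\xi)=u(\xi)\int_{\xi_0}^\xi\tilde uf_1-\tilde u(\xi)\int_{-\infty}^\xi uf_1$$
solves $-w''+Yw=f_1$. Since $f_1\perp u$, the second integral may be taken from
either end of $J_k$. On the barriers it is therefore
$\lesssim e^{-\rho}\|f\|$, and it vanishes outside $I_k$. The first integral is
$\lesssim\min(e^\rho,k^{2K})\|f\|$. It follows that $\|w\|\lesssim\|f\|$, and
that $|w|+|w'|\lesssim k^{-2K}\|f\|$ on the support of $\theta_k'$. Thus
$R_kf=T_k\theta_kw$ satisfies iii). \hfill$\Box$

\end{document}
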